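\documentclass[10pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{problem}[theorem]{Problem}
\def\MN{{\mathbb{N}}}
\def\MZ{{\mathbb{Z}}}
\def\MR{{\mathbb{R}}}
\def\CN{{\mathcal{N}}}
\newcommand{\gp}[1]{{\langle #1 \rangle}}

\title{Power Circuits, Two Bases, and Hilbert's Tenth Problem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Power circuits compute with integers by addition, subtraction and exponentiation in a fixed base. Solvability of equations between such circuits is in NP when there is one base. We prove that it is undecidable when there are two multiplicatively independent bases. In fact, every recursively enumerable set is a projection of the set of natural solutions of a system of \emph{linear} equations in the quantities $x_j$, $2^{x_j}$, $3^{x_j}$. More generally, multiplication is existentially definable from addition, the function $\alpha^x$, and a single predicate for a geometric sequence with an independent ratio, such as the powers of another base or the Fibonacci numbers. This settles the decision problem for the existential theory of $\gp{\MN;+,\alpha^x,\beta^x}$, which was left open by Karimov, Luca, Nieuwveld, Ouaknine and Worrell. The proof uses continued fractions and Szemer\'edi's theorem.
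\end{abstract}

\tableofcontents

\section{Introduction}

This paper is about equations in which the unknowns are added and exponentiated but never multiplied. We show that with two bases no algorithm decides whether such equations have a solution.

\subsection{Motivation}

Hilbert's tenth problem was answered in the negative first for exponential Diophantine equations \cite{DPR} and then for polynomial ones \cite{Mat}. In both cases the equations contain products of unknowns. Without products the picture is different. Linear equations over $\MN=\{0,1,2,\ldots\}$ are decidable, and by a theorem of Semenov \cite{Sem} they remain decidable when terms $2^x$ are allowed.

The solutions may then be towers of exponentials, far too large to write in binary. Myasnikov, Ushakov and Won \cite{MUW} introduced \emph{power circuits} as a data structure for such numbers, and showed how to add, shift and compare them in polynomial time. This led to a polynomial time solution of the word problem in the Baumslag group \cite{MUW2}. Their results hold in any one base. We ask what happens when two bases meet in the same circuit.

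\subsection{Algorithmic problems for power circuits}

A power circuit is a finite directed acyclic graph with signs on its edges and on some marked vertices. Each leaf carries a variable or the constant $0$. Every other vertex carries a base $\alpha\ge2$ and has the value $\alpha^s$, where $s$ is the signed sum of the values of its successors. The value of the circuit is the signed sum of the values of the marked vertices, and it is defined when all exponents $s$ are non-negative. In \cite{MUW} all bases are equal. Every term built from variables, $0$, $1$, $+$, $-$ and exponentials with constant bases is realized by such a circuit.

Two problems about circuits with variables will concern us. The \emph{Diophantine problem} asks whether a given circuit takes the value $0$. The \emph{equivalence problem} asks whether two circuits define the same partial function. In both, the variables range over $\MN$.

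The Diophantine problem is posed in \cite[Section 10]{MUW} for the structure $\gp{\MN_{>0};+,x\cdot2^y,\le,1}$, and Rybalov \cite{Ryb} proved that it is undecidable there. Gray and Levine \cite{GL} proved undecidability for equations in the Baumslag group. However, the operation $x\cdot2^y$ multiplies an unknown by another quantity, while the term attached to a power circuit uses only $+$, $-$ and $2^y$. For that language the answer is the opposite one. Chistikov, Mansutti and Starchak \cite{CMS} proved that the existential theory of $\gp{\MN;+,\alpha^x}$ is in NP for every integer $\alpha\ge2$.

\subsection{Arithmetic with two bases}

Integers $\alpha,\beta\ge2$ are \emph{multiplicatively independent} if $\log\beta/\log\alpha$ is irrational. Write $\alpha^\MN$ for the set of powers of $\alpha$, regarded as a predicate. It is weaker than the function $\alpha^x$, because it gives no access to the exponent.

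Hieronymi and Schulz \cite{HS} proved that the full first-order theory of $\gp{\MN;+,\alpha^\MN,\beta^\MN}$ is undecidable for independent $\alpha,\beta$. Their proof needs alternating quantifiers. Indeed, Karimov, Luca, Nieuwveld, Ouaknine and Worrell \cite{KLNOW} proved that the existential theory of this structure is decidable.

The same authors considered the existential theory of $\gp{\MN;+,\alpha^x,\beta^x}$. They showed that a decision procedure for it would decide whether a given pattern of digits occurs in an expansion of $\log_\beta\alpha$, and they left its decidability open. As far as we know, undecidability was not known for any finite set of bases.

\subsection{Our results}

Let $\alpha,\beta\ge2$ be multiplicatively independent integers. We prove that \emph{every recursively enumerable subset of $\MN^k$ is a projection of the set of solutions in $\MN$ of a system}
\begin{equation}\label{eq:system}
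\sum_{j=1}^{l}\bigl(a_{ij}\,x_j+b_{ij}\,\alpha^{x_j}+c_{ij}\,\beta^{x_j}\bigr)=d_i,\qquad i=1,\ldots,r,
\end{equation}
\emph{with integer coefficients} (Theorem \ref{th:systems}). So solvability of such systems is undecidable, and so are the Diophantine and equivalence problems for power circuits with two independent bases. Together with \cite{CMS} this determines the decidability of the existential theory for every finite set of integer bases (Corollary \ref{co:dichotomy}).

Only one of the two exponentials has to be a function. We prove that \emph{multiplication is existentially definable in $\gp{\MN;+,\alpha^x,\beta^\MN}$} (Theorem \ref{th:main}). This is sharp in the following sense: the existential theory becomes decidable if the predicate is removed \cite{Sem}, or if the function is weakened to a predicate \cite{KLNOW}. The set $\beta^\MN$ may be replaced by other sets of geometric growth, for example by the Fibonacci numbers.

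The proof has three steps. By comparing a power of $\beta$ with a power of $\alpha$ one can locate the number $b\log\beta-a\log\alpha$ with variable precision. This observation already underlies the hardness result of \cite{KLNOW}. Our first step is to compare $\beta^b\alpha^{-a}$ with a \emph{fraction} $R$ whose numerator and denominator are short sums of powers of $\alpha$.

The pairs $(a,\,b\log\beta-a\log\alpha)$ form a lattice in the plane. After rescaling, the first step allows us to say that a point $(0,R)$ is close to this lattice. Suppose $(0,R)$ is very close to a point of order $N$ in the quotient torus. Then $(0,AR)$ is close to the lattice exactly when $N$ divides $A$. For $N=\alpha^d-1$ and $A=\alpha^y-1$ this expresses that $d$ divides $y$. That is the second step.

The third step is to show that a suitable $R$ exists. This looks like a question about the digits of numbers such as $\log_\beta\alpha$, of which almost nothing is known. But a fraction with denominator $\alpha^x-1$ adds up the shifts of a digit sequence along an arithmetic progression, and Szemer\'edi's theorem supplies progressions along which these shifts nearly agree. As a result, the only property of $\log_\beta\alpha$ that we use is its irrationality.

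\subsection{Outline}

In Section \ref{se:sums} we introduce power sums and compare their ratios with $\beta^b\alpha^{-a}$.

In Section \ref{se:lattices} we define the lattices, and show that one can certify the scales at which they have no short vectors.

In Section \ref{se:fractions} we prove the density theorem for fractions. This section is independent of the previous two.

In Section \ref{se:divisibility} we define divisibility by odd numbers.

In Section \ref{se:equations} we define multiplication and deduce the results on equations and circuits.

Section \ref{se:open} lists some open problems.

\section{Power sums}\label{se:sums}

In this section we fix the setting and prove the only statement in which the second base is used directly, Proposition \ref{pr:window}.

\subsection{Elementary properties}

A set $B=\{b_0,b_1,\ldots\}$ of positive integers is \emph{geometric with ratio $\beta$}, where $\beta>1$ is real, if
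\begin{equation}\label{eq:geometric}
b_n=c\beta^n+O\bigl(\beta^{(1-\gamma)n}\bigr)
\end{equation}
for some real $c,\gamma>0$. Examples are the powers of an integer $\beta\ge2$, the Fibonacci numbers, and the numbers $\lfloor\beta^n\rfloor$.

From now on we fix an integer $\alpha\ge2$ and a geometric set $B$ with ratio $\beta$ such that $\log\beta/\log\alpha$ is irrational. Put
$$\CN=\gp{\MN;+,\alpha^x,B,0,1}.$$
A relation is \emph{Diophantine} if it is defined in $\CN$ by a formula built from atomic formulas with $\wedge$, $\vee$ and $\exists$. We use integer variables freely, writing each as a difference of two natural ones. Linear equations and inequalities with integer coefficients are Diophantine, and so is divisibility by a fixed number.

A \emph{power sum} in integer variables $\bar z$ is an expression
$$U(\bar z)=c_1\alpha^{\ell_1(\bar z)}+\ldots+c_k\alpha^{\ell_k(\bar z)},$$
where the $c_i$ are integers and the $\ell_i$ are affine forms with integer coefficients. Sums and products of power sums are power sums. We call $U$ \emph{proper} at $\bar z$ if all $\ell_i(\bar z)\ge0$.

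\begin{lemma}\label{le:elementary}
Let $U$ be a power sum and $w$ an integer variable. The following relations are Diophantine:
\begin{enumerate}
\item[1)] ``$U$ is proper at $\bar z$ and $w<U(\bar z)$'', and the same with $>$ in place of $<$;
\item[2)] $U(\bar z)>0$, and $U(\bar z)\ge0$.
\end{enumerate}
\end{lemma}

\begin{proof}
For 1) introduce natural variables $y_i=\ell_i(\bar z)$. The inequality is then linear in $w$ and the $\alpha^{y_i}$. For 2) note that $U>0$ if and only if for some $s$ the sum $\alpha^sU$ is proper and greater than $0$. For $U\ge0$ require it to be proper and greater than $-1$.
\end{proof}

The lemma does not allow us to multiply the variable $w$ by a power sum.

\subsection{Comparison with a fraction}

\begin{proposition}\label{pr:window}
Let $U_1,U_2,V$ be power sums in $\bar z$. The following relation in the integer variables $a,\bar z$ is Diophantine: $U_1>0$, $V>0$, and there is $b\in\MZ$ with
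\begin{equation}\label{eq:window}
\frac{U_1}{V}<\beta^b\alpha^{-a}<\frac{U_2}{V}.
\end{equation}
\end{proposition}

\begin{proof}
For $k\ge1$ put $\lambda=1+\alpha^{-k}$ and $\mu=1-\alpha^{-k}$. By (\ref{eq:geometric}) we have $\log(b_n/c\beta^n)=O(b_n^{-\gamma})$, and $\log\lambda\ge\alpha^{-k}/2$. Hence there is an integer $C\ge1$ such that for all $k\ge1$
\begin{equation}\label{eq:ratio}
b_p,b_q>\alpha^{Ck}\quad\Longrightarrow\quad\lambda^{-1}\le\frac{\beta^{q-p}}{b_q/b_p}\le\lambda .
\end{equation}

Assume $U_1,V>0$. We claim that (\ref{eq:window}) has a solution $b$ if and only if there are integers $k\ge1$ and $s$, and elements $w,w'\in B$ greater than $\alpha^{Ck}$, such that
\begin{equation}\label{eq:witness}
\alpha^sV<w<\lambda\,\alpha^sV,\qquad \lambda^2\alpha^{s+a}U_1<w'<\mu\,\alpha^{s+a}U_2,
\end{equation}
and the four bounds in (\ref{eq:witness}), as power sums in $k,s,a,\bar z$, are proper. By Lemma \ref{le:elementary} the claim proves the proposition.

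Suppose (\ref{eq:witness}) holds, with $w=b_p$ and $w'=b_q$. Then $U_2>0$ and
$$\lambda\,\frac{U_1}{V}<\frac{b_q}{b_p}\,\alpha^{-a}<\mu\,\frac{U_2}{V}.$$
By (\ref{eq:ratio}) and $\lambda\mu<1$, the integer $b=q-p$ satisfies (\ref{eq:window}).

Conversely, let $b$ satisfy (\ref{eq:window}). Choose $k$ so large that
$$\lambda^3\,\frac{U_1}{V}<\beta^b\alpha^{-a}<\mu\lambda^{-2}\,\frac{U_2}{V}.$$
We have $\log b_p=p\log\beta+\log c+o(1)$, and $\log\beta/\log\alpha$ is irrational. So every tail of the sequence $\log b_p$ is dense modulo $\log\alpha$. Therefore there are pairs $(p,s)$, with both entries arbitrarily large, such that $V<b_p\alpha^{-s}<\lambda V$. Take such a pair for which $q=p+b\ge0$, both $b_p$ and $b_q$ exceed $\alpha^{Ck}$, and the four bounds are proper. By (\ref{eq:ratio}),
$$\lambda^{-1}V\beta^b\alpha^{-a}<b_q\,\alpha^{-s-a}<\lambda^2V\beta^b\alpha^{-a}.$$
By the choice of $k$, the elements $w=b_p$ and $w'=b_q$ satisfy (\ref{eq:witness}).
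\end{proof}

\section{Lattices}\label{se:lattices}

In this section we restate Proposition \ref{pr:window} geometrically. We use the maximum norm $\|\cdot\|$ on $\MR^2$ and put $\tau=\log\beta$.

\subsection{The lattices $L_n$ and the sets $M_n$}

For $n\in\MN$ define
\begin{align*}
L_n&=\bigl\{\bigl(\alpha^{-n}a,\ \alpha^n\log(\beta^b\alpha^{-a})\bigr)\ :\ a,b\in\MZ\bigr\},\\
M_n&=\bigl\{\bigl(\alpha^{-n}a,\ \alpha^n(\beta^b\alpha^{-a}-1)\bigr)\ :\ a,b\in\MZ\bigr\}.
\end{align*}
The set $L_n$ is a lattice of covolume $\tau$. The set $M_n$ is not a lattice, but it is the one our formulas can describe. Points of $L_n$ and $M_n$ with the same $a,b$ are said to \emph{correspond}. They have equal first coordinates, and their second coordinates have the same sign.

\begin{lemma}\label{le:taylor}
Let $v\in L_n$ and $w\in M_n$ correspond. If the second coordinate of one of them is at most $H$ in absolute value, where $H\le\alpha^n/2$, then $\|v-w\|\le H^2\alpha^{-n}$.
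\end{lemma}

\begin{proof}
For $|t|\le1/2$ we have $|\log(1+t)-t|\le t^2$ and $|e^t-1-t|\le t^2$.
\end{proof}

\begin{lemma}\label{le:box}
Let $I_1,I_2,U_1,U_2,V$ be power sums in $\bar z$. The following relation in $n\in\MN$ and $\bar z$ is Diophantine: the sums $\alpha^nI_1$ and $\alpha^nI_2$ are proper, $V>0$, $U_1/V>-\alpha^n$, and $M_n$ meets the open box
$$(I_1,I_2)\times(U_1/V,\ U_2/V).$$
\end{lemma}

\begin{proof}
The set $M_n$ meets the box if and only if there are integers $a,b$ with
$$\alpha^nI_1<a<\alpha^nI_2,\qquad\frac{V+\alpha^{-n}U_1}{V}<\beta^b\alpha^{-a}<\frac{V+\alpha^{-n}U_2}{V}.$$
Apply Lemma \ref{le:elementary} and Proposition \ref{pr:window}.
\end{proof}

\subsection{Balanced scales}

The absence of short vectors in $L_n$ is a universal statement. It can nevertheless be certified by exhibiting two vectors. Fix an integer $K\ge\max\{\alpha,\tau+1\}$.

\begin{definition}
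A number $n\in\MN$ is \emph{balanced} if $\alpha^n\ge2K$ and $M_n$ meets both open boxes $(0,K)\times(0,K)$ and $(0,K)\times(-K,0)$.
\end{definition}

By Lemma \ref{le:box} the set of balanced numbers is Diophantine.

\begin{lemma}\label{le:no-short}
If $n$ is balanced, then every non-zero $v\in L_n$ satisfies $\|v\|\ge\tau/(4K)$.
\end{lemma}

\begin{proof}
Let $v_1,v_2\in L_n$ correspond to points of $M_n$ in the two boxes. By Lemma \ref{le:taylor} their norms are at most $2K$. Their first coordinates are positive and their second coordinates have opposite signs, so they are linearly independent. Hence $\det(v,v_i)\ne0$ for some $i$, and
$$\tau\le|\det(v,v_i)|\le2\|v\|\,\|v_i\|\le4K\|v\|.\qedhere$$
\end{proof}

\begin{lemma}\label{le:limit}
There are a lattice $\Lambda\subset\MR^2$ of covolume $\tau$ and an infinite set $S$ of balanced numbers with the following property. For every $v\in\Lambda$, the distance from $v$ to $M_n$ tends to $0$ as $n\to\infty$ in $S$.
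\end{lemma}

\begin{proof}
Let $p_i/q_i$ be the convergents of the irrational number $\xi=\log\alpha/\log\beta$. The numbers $p_i-q_i\xi$ alternate in sign, $|p_i-q_i\xi|<1/q_{i+1}$, and $p_{i+1}q_i-p_iq_{i+1}=\pm1$; see \cite[Chapter X]{HW}. Given $i$, choose $n$ with $\alpha^n\le q_{i+1}<\alpha^{n+1}$. The two vectors
$$\bigl(\alpha^{-n}q_j,\ \alpha^n\tau(p_j-q_j\xi)\bigr),\qquad j=i,\ i+1,$$
form a basis of $L_n$. Their first coordinates lie in $(0,\alpha)$. Their second coordinates have opposite signs and are less than $\tau$ in absolute value. By Lemma \ref{le:taylor}, $n$ is balanced once $i$ is large.

These bases are bounded and have determinant $\pm\tau$. So along some infinite set $S$ of the numbers $n$ they converge to a basis of a lattice $\Lambda$ of covolume $\tau$. Every $v\in\Lambda$ is a limit of points of $L_n$, $n\in S$. By Lemma \ref{le:taylor} it is also the limit of the corresponding points of $M_n$.
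\end{proof}

\section{Short fractions}\label{se:fractions}

A \emph{short fraction} is a number of the form
\begin{equation}\label{eq:short}
R=\frac{\alpha^{k_1}+\alpha^{k_2}+\alpha^{k_3}+\alpha^{k_4}-\alpha^{k_5}-\alpha^{k_6}-\alpha^{k_7}-\alpha^{k_8}}{(\alpha^{d_1}-1)(\alpha^{d_2}-1)}
\end{equation}
with $k_1,\ldots,k_8\in\MZ$ and integers $d_1,d_2\ge1$. This section is devoted to the following theorem, on which the rest of the paper depends.

\begin{theorem}\label{th:density}
Let $\Lambda\subset\MR^2$ be any lattice and $P\in\MR^2$ any non-zero vector. Let $Z$ be the closure of the set
$$\{RP+v\ :\ R\text{ is a short fraction},\ v\in\Lambda\}.$$
Then $\MR e\subseteq Z$ for some primitive vector $e\in\Lambda$.
\end{theorem}

We use Szemer\'edi's theorem \cite{Sz}: \emph{a subset of $\MN$ of positive upper density contains non-constant arithmetic progressions of every finite length.} The device of finding small differences and then spreading out their multiples comes from Furstenberg's work on multiplicatively invariant sets \cite{Fu}.

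Clearly $Z+\Lambda=Z=-Z$. Give the torus $T=\MR^2/\Lambda$ the quotient metric, and let $f(i)\in T$ be the image of $\alpha^iP$. Call a point $p\in T$ \emph{frequent} if for every neighborhood $W$ of $p$ the set $\{i\in\MN: f(i)\in W\}$ has positive upper density. Let $Y$ be the set of frequent points. We consider two cases.

\subsection{Infinitely many frequent points}

\begin{lemma}\label{le:infinite}
If $Y$ is infinite, then $Z$ contains a line through the origin.
\end{lemma}

\begin{proof}
Let $p\in Y$, $j\ge1$ and $\varepsilon>0$. By Szemer\'edi's theorem there are $i\ge0$ and $x\ge1$ such that all the points $f(i),f(i+x),\ldots,f(i+(j-1)x)$ lie within $\varepsilon/j$ of $p$. Their sum lies within $\varepsilon$ of $jp$, and it is the image of
$$\bigl(\alpha^i+\alpha^{i+x}+\ldots+\alpha^{i+(j-1)x}\bigr)P=\frac{\alpha^{i+jx}-\alpha^i}{\alpha^x-1}\,P .$$
The difference of two fractions of this kind is a short fraction. Hence, for all $p,p'\in Y$ and $j\ge1$, the set $Z$ contains the whole preimage of $j(p-p')$ in $\MR^2$.

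Since $T$ is compact, $Y$ contains pairs of distinct points arbitrarily close to each other. Lifting their differences, we get non-zero vectors $u_l\to0$ in $\MR^2$ all of whose positive integer multiples lie in $Z$. We may assume that $u_l/\|u_l\|$ converges to a vector $u$. For real $t>0$ the points $\lceil t/\|u_l\|\rceil u_l\in Z$ converge to $tu$. As $Z$ is closed and symmetric, $\MR u\subseteq Z$.
\end{proof}

\subsection{Finitely many frequent points}

\begin{lemma}\label{le:finite}
If $Y$ is finite, then $\MR P\subseteq Z$.
\end{lemma}

\begin{proof}
Since $f(i+1)=\alpha f(i)$, multiplication by $\alpha$ maps $Y$ into itself. A finite set has only finitely many self-maps, so there are $0\le i_1<i_2$ such that the integer $D=\alpha^{i_2}-\alpha^{i_1}$ satisfies $Dp=0$ for all $p\in Y$. Put $P'=DP$, a non-zero vector of $\MR^2$.

For $\varepsilon>0$ let
$$E_\varepsilon=\{i\in\MN\ :\ \operatorname{dist}(\alpha^iP',\Lambda)\ge\varepsilon\}.$$
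If $i\in E_\varepsilon$, then $f(i)$ lies in the compact set $\{p\in T:\operatorname{dist}(Dp,0)\ge\varepsilon\}$. This set contains no frequent point. It is therefore covered by finitely many open sets, each of which $f$ visits with density zero. So $E_\varepsilon$ has density zero.

Fix integers $j\ge1$ and $k\le0$, and fix $\varepsilon>0$. Let $H$ be large. For each $r$ with $1\le r<j$, at most $|E_\varepsilon\cap[0,2jH]|=o(H)$ integers $x\in[H,2H]$ satisfy $k+rx\in E_\varepsilon$. Hence there are arbitrarily large $x$ such that
\begin{equation}\label{eq:silent}
\operatorname{dist}(\alpha^{k+rx}P',\Lambda)<\varepsilon\qquad\text{for }1\le r<j .
\end{equation}
For such an $x$ put $X=\alpha^x$ and
$$R=\frac{D\,\alpha^kX^{j+1}}{(X-1)^2}.$$
This is a short fraction: its numerator has two terms, and we may add three cancelling pairs. The identity
$$X^{j+1}=(X-1)^2\sum_{r=0}^{j-1}(j-r)X^r+(j+1)X-j$$
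gives
$$RP=j\alpha^kP'+\sum_{r=1}^{j-1}(j-r)\,\alpha^{k+rx}P'+\frac{(j+1)X-j}{(X-1)^2}\,\alpha^kP'.$$
By (\ref{eq:silent}) the middle sum lies within $j^2\varepsilon$ of $\Lambda$. The last term tends to $0$ as $x\to\infty$. Since $\varepsilon$ is arbitrary, $j\alpha^kP'\in Z$. The numbers $\pm j\alpha^k$ are dense in $\MR$, so $\MR P=\MR P'\subseteq Z$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:density}]
By Lemmas \ref{le:infinite} and \ref{le:finite}, $Z$ contains a line $\ell$ through the origin. If $\ell$ contains a non-zero vector of $\Lambda$, it contains a primitive one. Otherwise $\ell+\Lambda$ is dense in $\MR^2$ by Kronecker's theorem. Then $Z=\MR^2$, and any primitive vector will do.
\end{proof}

\section{Divisibility}\label{se:divisibility}

In this section we prove the following theorem.

\begin{theorem}\label{th:divisibility}
The relation ``$2x+1$ divides $y$'' on $\MN^2$ is Diophantine.
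\end{theorem}

\subsection{Certificates}

For $x,y,m\in\MN$ we use the notation
\begin{gather*}
N=\alpha^{2x+1}-1,\qquad A=\alpha^y-1,\qquad G=\alpha^{2x+1+y},\\
\varepsilon=\alpha^{-m},\qquad\delta=9G\varepsilon,\qquad\rho=K\alpha^{-x}.
\end{gather*}
All six quantities are power sums in $x,y,m$. Note that $1\le N\le G$ and $0\le A\le G$. Recall also that
\begin{equation}\label{eq:gcd}
\gcd(N,A)=\alpha^{\gcd(2x+1,\,y)}-1 .
\end{equation}

\begin{definition}
A \emph{certificate} for $(x,y)$ consists of numbers $m,h,n\in\MN$ and a short fraction $R$ such that:
\begin{enumerate}
\item[(C1)] $n$ is balanced;
\item[(C2)] $G|R|+K\le\alpha^h$ and $n\ge2h+m+x$;
\item[(C3)] there are $w_1,w_2\in M_n$ with $\|w_1-(0,NR)\|<\varepsilon$ and $\|w_2-(0,AR)\|<\varepsilon$;
\item[(C4)] there is $w_0\in M_n$ with $\delta<\|w_0-(0,R)\|<\rho$.
\end{enumerate}
\end{definition}

\begin{lemma}\label{le:certificate}
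The set of pairs $(x,y)$ that have a certificate is Diophantine.
\end{lemma}

\begin{proof}
We quantify over $m,h,n$ and over the ten integer parameters in (\ref{eq:short}). Then $R$ is a quotient of power sums with a positive denominator. Condition (C1) is Diophantine, and so is (C2), by Lemma \ref{le:elementary}, after clearing the denominator.

Condition (C3) says that $M_n$ meets two open boxes. Condition (C4) says that $M_n$ meets at least one of the four open boxes
\begin{gather*}
(\delta,\rho)\times(R-\rho,R+\rho),\qquad(-\rho,-\delta)\times(R-\rho,R+\rho),\\
(-\rho,\rho)\times(R+\delta,R+\rho),\qquad(-\rho,\rho)\times(R-\rho,R-\delta).
\end{gather*}
In the presence of (C2), the sums $\alpha^n\varepsilon$, $\alpha^n\delta$ and $\alpha^n\rho$ are proper. Also, $h\ge1$, and in each of the six boxes the lower end of the second interval is at least $-\alpha^h>-\alpha^n$. So Lemma \ref{le:box} applies.
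\end{proof}

\subsection{A certificate implies divisibility}

Let $x_0$ be a natural number with $\alpha^{(x_0-1)/3}\ge16K^2/\tau$.

\begin{proposition}\label{pr:sound}
If $x\ge x_0$ and $(x,y)$ has a certificate, then $2x+1$ divides $y$.
\end{proposition}

\begin{proof}
Let $v_0,v_1,v_2\in L_n$ correspond to $w_0,w_1,w_2$. By (C2) the second coordinates of the $w_i$ are at most $\alpha^h\le\alpha^n/2$ in absolute value. So Lemma \ref{le:taylor} gives
$$\|v_i-w_i\|\le\alpha^{2h-n}\le\varepsilon .$$
Put $u=(0,R)-v_0$. By (C4) we have $\varepsilon<\delta<\rho$, and therefore
\begin{equation}\label{eq:u}
8G\varepsilon<\|u\|<2\rho .
\end{equation}

Let $g=\gcd(N,A)\ge1$, and write $g=rN+sA$ with integers $|r|,|s|\le G$. Consider the vector
$$v=rv_1+sv_2-gv_0\in L_n .$$
We have
$$v-gu=r\bigl(v_1-(0,NR)\bigr)+s\bigl(v_2-(0,AR)\bigr).$$
By (C3) and (\ref{eq:u}), $\|v-gu\|\le4G\varepsilon<\|u\|/2$. It follows that $v\ne0$ and $\|v\|<2g\|u\|<4g\rho$. Since $n$ is balanced, Lemma \ref{le:no-short} gives $\tau/(4K)<4gK\alpha^{-x}$, that is,
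\begin{equation}\label{eq:g}
g>\frac{\tau\,\alpha^x}{16K^2}.
\end{equation}

Suppose $2x+1$ does not divide $y$. Since $2x+1$ is odd, $\gcd(2x+1,y)\le(2x+1)/3$. So $g<\alpha^{(2x+1)/3}$ by (\ref{eq:gcd}). Together with (\ref{eq:g}) this gives $\alpha^{(x-1)/3}<16K^2/\tau$, contrary to $x\ge x_0$.
\end{proof}

\subsection{Divisibility implies a certificate}

\begin{proposition}\label{pr:complete}
If $2x+1$ divides $y$, then $(x,y)$ has a certificate.
\end{proposition}

\begin{proof}
By (\ref{eq:gcd}), $N$ divides $A$. Take $\Lambda$ and $S$ from Lemma \ref{le:limit}, and apply Theorem \ref{th:density} to $\Lambda$ and $P=(0,1)$. We obtain a primitive $e\in\Lambda$ with $\MR e+\Lambda\subseteq Z$. The lattice
$$\Lambda'=\Lambda+\MZ\,\frac eN$$
lies in $Z$ and has covolume $\tau/N$. By Minkowski's convex body theorem it contains a vector $u\ne0$ with $\|u\|\le\sqrt{\tau/N}$. Since $N\ge\alpha^{2x}$ and $\sqrt\tau<K$, we have $\|u\|<\rho$. Note that $Nu\in\Lambda$, and hence $Au\in\Lambda$.

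We now choose $m$, $R$, $h$ and $n$, in this order. Choose $m$ so large that $\delta<\|u\|$. Since $u\in Z$, there are a short fraction $R$ and a vector $v_0\in\Lambda$ for which $(0,R)-v_0$ is as close to $u$ as we please. Choose them so that
$$\|(0,R)-v_0-u\|<\varepsilon/G\qquad\text{and}\qquad\delta<\|(0,R)-v_0\|<\rho .$$
The vectors $v_1=N(v_0+u)$ and $v_2=A(v_0+u)$ belong to $\Lambda$, and they satisfy
$$\|v_1-(0,NR)\|<\varepsilon,\qquad\|v_2-(0,AR)\|<\varepsilon .$$
Choose $h$ with $G|R|+K\le\alpha^h$. Every sufficiently large $n\in S$ satisfies (C1) and (C2). By Lemma \ref{le:limit}, the points $v_0,v_1,v_2$ are limits of points of $M_n$ as $n\to\infty$ in $S$. The inequalities above are strict, so (C3) and (C4) also hold for all sufficiently large $n\in S$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:divisibility}]
For $x\ge x_0$, Propositions \ref{pr:sound} and \ref{pr:complete} show that $2x+1$ divides $y$ if and only if $(x,y)$ has a certificate. This is Diophantine by Lemma \ref{le:certificate}. Each of the finitely many cases $x<x_0$ is divisibility by a fixed number.
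\end{proof}

\begin{remark}
Szemer\'edi's theorem and the limit lattice $\Lambda$ serve only to show that certificates exist. The defining formula depends only on $\alpha$ and the constants $C$, $K$, $x_0$. For $B=\beta^\MN$ one can take $C=1$, so the formula can be written down from $\alpha$ and $\beta$.
\end{remark}

\section{Equations and power circuits}\label{se:equations}

In this section we pass from divisibility to multiplication and then draw the consequences.

\subsection{Multiplication}

Recovering squares from divisibility is a classical idea, going back to J.~Robinson \cite{Rob}. The size bound that it requires is supplied here by the function $\alpha^x$.

\begin{lemma}\label{le:square}
The relation $z=x^2$ is Diophantine.
\end{lemma}

\begin{proof}
It suffices to treat $x\ge\alpha^2$, since the other cases are finite in number. We claim that then $z=x^2$ if and only if $4z\ge25$,
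$$2x+1\mid4z-1,\qquad2x+3\mid4z-9,\qquad2x+5\mid4z-25,$$
and there is $k\in\MN$ with $\alpha^k\le x$ and $z<\alpha^{2k+2}$. These conditions are Diophantine by Theorem \ref{th:divisibility}.

They hold for $z=x^2$, with the largest possible $k$. Conversely, suppose they hold. The three moduli are pairwise coprime, and each divides $4(z-x^2)$. Their product exceeds $8x^3$. On the other hand $0\le z<\alpha^2x^2$, so $4|z-x^2|<4\alpha^2x^2\le4x^3$. Hence $z=x^2$.
\end{proof}

\begin{theorem}\label{th:main}
Let $\alpha\ge2$ be an integer, and let $B$ be a geometric set with ratio $\beta$ such that $\log\beta/\log\alpha$ is irrational. Then multiplication, and every recursively enumerable relation on $\MN$, is positive existentially definable in $\gp{\MN;+,\alpha^x,B,0,1}$. In particular, the existential theory of this structure is undecidable.
\end{theorem}

\begin{proof}
We have $z=xy$ if and only if $2z+x^2+y^2=(x+y)^2$. So multiplication is Diophantine by Lemma \ref{le:square}. By the Davis--Putnam--Robinson--Matiyasevich theorem \cite{Mat}, every recursively enumerable relation on $\MN$ is positive existentially definable in $\gp{\MN;+,\cdot,0,1}$. Hence it is Diophantine in our sense. Applying this to a set that is recursively enumerable but not recursive gives undecidability.
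\end{proof}

For example, the theorem applies to every $\alpha\ge2$ and the set of Fibonacci numbers, because no positive power of the golden ratio is rational.

\subsection{Systems of linear-exponential equations}

\begin{theorem}\label{th:systems}
Let $\alpha,\beta\ge2$ be multiplicatively independent integers. Every recursively enumerable subset of $\MN^k$ is the projection to the first $k$ coordinates of the set of solutions in $\MN$ of a system (\ref{eq:system}). There is no algorithm that decides whether a given system (\ref{eq:system}) has a solution in $\MN$.
\end{theorem}

\begin{proof}
Apply Theorem \ref{th:main} with $B=\beta^\MN$, and replace each atomic formula $B(w)$ by $\exists t\,(w=\beta^t)$. With new variables for subterms, every atomic formula defines a projection of the solution set of a system (\ref{eq:system}). Such projections are closed under $\wedge$ and $\exists$. It remains to treat $\vee$.

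Let $\Sigma_1$ and $\Sigma_2$ be two systems. Replace each of their equations $E=0$ by $E=p-q$, with new natural variables $p,q$. Let $s_\nu$ be the sum of all the new variables of $\Sigma_\nu$. For any values of the old variables the modified equations are solvable, and they are solvable with $s_\nu=0$ exactly when $\Sigma_\nu$ holds. Now add the equations
$$s=s_1+s_2,\qquad\alpha^{s_1}+\alpha^{s_2}=\alpha^s+1 .$$
They imply $(\alpha^{s_1}-1)(\alpha^{s_2}-1)=0$, and they are solvable in $s$ whenever $s_1=0$ or $s_2=0$. So the resulting system defines the disjunction.

The last assertion follows by taking a non-recursive set with $k=1$ and adding an equation $x_1=d$.
\end{proof}

The proof shows that the left-hand sides in (\ref{eq:system}) can be fixed once and for all. Only one constant on the right has to vary.

\begin{corollary}\label{co:dichotomy}
Let $\alpha_1,\ldots,\alpha_k\ge2$ be integers. The existential theory of $\gp{\MN;+,\alpha_1^x,\ldots,\alpha_k^x,0,1}$ is in NP if all the $\alpha_i$ are powers of one integer, and it is undecidable otherwise.
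\end{corollary}

\begin{proof}
If $\alpha_i=\alpha^{m_i}$ for all $i$, then $\alpha_i^x=\alpha^{m_ix}$, and the result of \cite{CMS} for one base applies. Otherwise two of the bases are multiplicatively independent, and Theorem \ref{th:systems} applies.
\end{proof}

\begin{corollary}
Let $u(x)=2^x+3^x$. The existential theory of $\gp{\MN;+,u,0,1}$ is undecidable.
\end{corollary}

\begin{proof}
We have $2^x=3u(x)-u(x+1)$ and $3^x=u(x+1)-2u(x)$.
\end{proof}

\subsection{Power circuits with two bases}

\begin{theorem}
For power circuits with two multiplicatively independent bases $\alpha,\beta$, both the Diophantine problem and the equivalence problem are undecidable.
\end{theorem}

\begin{proof}
Write a system (\ref{eq:system}) as equations $E_i=F_i$ in which all coefficients are non-negative. The term
$$\Delta=\sum_i\bigl(\alpha^{2E_i}+\alpha^{2F_i}-2\alpha^{E_i+F_i}\bigr)$$
is realized by a power circuit that is defined for all natural values of the variables. Its value is $\sum_i(\alpha^{E_i}-\alpha^{F_i})^2$. So $\Delta$ is non-negative, and it vanishes exactly at the solutions of the system. By Theorem \ref{th:systems} the Diophantine problem is undecidable.

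The circuit for $\alpha^{\Delta-1}-\alpha^{\Delta-1}$ is defined exactly where $\Delta\ne0$, and its value there is $0$. So it is equivalent to the zero circuit if and only if the system has no solution.
\end{proof}

\section{Open Problems}\label{se:open}

Our results concern circuits with variables. They leave open the comparison of constant circuits, which for one base takes polynomial time \cite{MUW}.

\begin{problem}
Can the values of two constant power circuits with bases $2$ and $3$ be compared in elementary time?
\end{problem}

Our proof needs at least one exponential as a function, and in Sections \ref{se:fractions} and \ref{se:divisibility} it needs the base of that function to be an integer.

\begin{problem}
Is the existential theory of $\gp{\MN;+,2^\MN,3^\MN,5^\MN}$ decidable?
\end{problem}

\begin{problem}
Let $F(x)$ be the $x$-th Fibonacci number. Is the existential theory of $\gp{\MN;+,F,2^\MN}$ decidable?
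\end{problem}

We have made no attempt to economize on unknowns.

\begin{problem}
What is the least number of unknowns for which solvability of the systems (\ref{eq:system}) is undecidable?
\end{problem}

\end{document}
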